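# Integral points on non-split Cartan modular curves of level $p^2$ and of composite level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baran determined the integral points of $X_{ns}^+(3^2)$. We show that for every sufficiently large prime $p$, all integral points of $X_{ns}^+(p^2)$ are CM points. The same holds for every sufficiently large level with at least two prime factors $\ge 7$, counted with multiplicity. The main step is the bound $\log|j|\ll_\varepsilon p^{3/2+\varepsilon}$ for integral points of $X_{ns}^+(p)$. The previous general bound had the form $p^{O(p)}$. These results are effective, and they hold uniformly over $\mathbb Q$ and all imaginary quadratic fields.

## 1. Introduction

Let $\mathcal A_N$ be the quadratic étale $\mathbb Z/N\mathbb Z$-algebra with $\mathcal A_N/p\mathcal A_N\cong\mathbb F_{p^2}$ for every prime $p\mid N$. As in [Ba1], let $C_{ns}^+(N)\subset \mathrm{GL}_2(\mathbb Z/N\mathbb Z)$ be generated by $\mathcal A_N^\times$ and the conjugations at the primes dividing $N$. It contains $\mathcal A_N^\times$ with index $2^{\omega(N)}$. Let $X_{ns}^+(N)$ be the associated modular curve. It covers $X_{ns}^+(N')$ whenever $N'\mid N$.

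Throughout, $K\subset\mathbb C$ is $\mathbb Q$ or an imaginary quadratic field. An *integral point over $K$* is a non-cuspidal point $P\in X_{ns}^+(N)(K)$ with $j(P)\in\mathcal O_K$. If $j(P)\neq0,1728$, it comes from an elliptic curve $E/K$ for which Galois acts on $E[N]$ through $C^+_{ns}(N)$.

### Previous results

Baran [Ba1] showed that $X_{ns}^+(9)$ has nine integral points over $\mathbb Q$, of which eight are CM. The integral points over $\mathbb Q$ are also known at the following levels:

- $24$ and $15$, from the work of Heegner and Siegel (see [Se, Appendix] and [Ch]);
- $7$ (Kenku [Ke]), $11$ (Schoof–Tzanakis [ST]), and $16,20,21$ (Baran [Ba2]);
- all primes $11\le p\le 97$, where they are all CM (Bajolet–Bilu–Matschke [BBM]).

All rational points have been determined at a few levels, including $13$ and $17$ [BDMTV], $27$ [BBHJM], $49$ [FL] and, in a recent preprint, $121$ [Ja]. These works treat one level at a time. To my knowledge, the integral points had not been determined at any level $N>1$ whose prime factors all exceed $97$.

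For general $p\geq 7$, the best height bound I know is due to Bajolet and Sha [BS]. Over $\mathbb Q$ it reads
$$\log|j(P)|<41993\cdot 13^p\,p^{2p+7.5}(\log p)^2 .$$
If $d\ge3$ divides $(p-1)/2$, they obtain $O_d(p^{6d+5}\log^2p)$, in which the exponent is at least $23$.

### New results

**Theorem A.** *For every $\varepsilon>0$ there is an effectively computable $c(\varepsilon)$ such that, for every prime $p\ge7$, every $K$ and every integral point $P$ of $X_{ns}^+(p)$ over $K$,*
$$\log^+|j(P)|\le c(\varepsilon)\,p^{3/2+\varepsilon}.$$

The exponent is smaller than $2$. Comparing with a known lower bound for the height of non-CM points gives the main result.

**Theorem B.** *For every $\varepsilon>0$ there is an effectively computable $N_0(\varepsilon)$ with the following property. If $N\ge N_0(\varepsilon)$ has a prime factor $p$ with $7\le p\le N^{2/3-\varepsilon}$, then every integral point of $X_{ns}^+(N)$, over every $K$, is a CM point.*

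*In particular, this holds for $N=p^2$ and for $N=pp'$, with $p,p'\ge7$ prime, as soon as $N$ exceeds an absolute effective constant.*

The field generated by a CM $j$-invariant has a real embedding. So in Theorem B, $j(P)$ is one of the thirteen rational CM values.

**Corollary C.** *Consider the levels $N$ that are not of the form $mp$ with $p$ prime and $m\in\{1,2,3,4,5,6,8,10,12\}$. For all but finitely many of them, every integral point of $X_{ns}^+(N)$ over $\mathbb Q$ is a CM point.*

I have not computed the constants. I do not determine the integral points at the excluded levels $mp$.

### Method

Siegel units turn an integral point into an approximate linear relation among logarithms of cyclotomic numbers (§2). This step follows [KL], [BS] and [BBM].

Applying Baker's inequality to one such linear form costs a factor exponential in the number of logarithms. We instead use many linear forms at once, at a positive proportion of the real places (§4). The framework is Schneider's method with Laurent's interpolation determinants [La], [Wa]. The idea that several simultaneous forms give better bounds appears in Loxton [Lo].

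We also need a zero estimate whose loss in the size of the box is only logarithmic in the dimension (§3). Like the estimates of Masser and Philippon [Ph], it intersects translates of a hypersurface. Here the translates are chosen at random.

All implied constants in §§2–5 are effective.

## 2. The relation attached to an integral point

Fix a prime $p\ge7$ and an integral point $P$ of $X_{ns}^+(p)$ over $K$. Write $j(P)=j(\tau)$ with $\tau$ in the standard fundamental domain, and put
$$q=e^{2\pi i\tau},\qquad X=\frac1p\log\frac1{|q|}.$$
Since $j(\tau)-q^{-1}$ is bounded on the fundamental domain,
$$\log^+|j(P)|=pX+O(1).\tag{1}$$
So we must prove $X\ll_\varepsilon p^{1/2+\varepsilon}$. We may assume that $X$ exceeds a sufficiently large absolute constant. In particular $j(P)\ne0,1728$.

### Notation

Let $d\ge3$ divide $(p-1)/2$, and put $G=\mathbb Z/d\mathbb Z$. Fix a surjective homomorphism $\operatorname{ind}:\mathbb F_p^\times\to G$. Through it, characters of $G$ are even Dirichlet characters. Let $\zeta=e^{2\pi i/p}$, and let $F\subset \mathbb Q(\zeta)\cap\mathbb R$ be the subfield of degree $d$. Let $\sigma$ be the generator of $\mathrm{Gal}(F/\mathbb Q)$ corresponding to $1\in G$.

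We view $\mathbb C[G]$ as the functions on $G$, with convolution $*$. We write $\mathbf 1$ for the constant function $1$, and $\hat f(\chi)=\sum_v f(v)\chi(v)$. Convolution by $f$ is a normal operator with eigenvalues $\hat f(\chi)$. Define
$$(\Psi f)(v)=\sum_{2u=v}f(u),\qquad\text{so that}\qquad \widehat{\Psi f}(\chi)=\hat f(\chi^2).$$
Then $\Psi$ is a ring homomorphism, and its operator norm for $\|\cdot\|_2$ is at most $\sqrt2$.

Let $\mathcal U$ be the group of totally positive elements of $\mathcal O_F[1/p]^\times$. It has rank $d$, because only one prime of $F$ lies above $p$. For $\alpha\in\mathcal U$, put $\operatorname{Log}\alpha=(\log\sigma^v\alpha)_{v\in G}$. Let
$$\xi=\prod_{\operatorname{ind}a=0}(1-\zeta^a)\in\mathcal U\cap\mathcal O_F,\qquad \ell=\operatorname{Log}\xi .$$
We have $\hat\ell(1)=\log p$, and $|\hat\ell(\chi)|=\sqrt p\,|L(1,\chi)|$ for $\chi\ne1$. The classical effective bounds for $L(1,\chi)$ [MV, Ch. 11] give
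$$1\ll|\hat\ell(\chi)|\ll\sqrt p\log p\quad\text{for all }\chi,\qquad |\hat\ell(\chi)|\gg\frac{\sqrt p}{\log p}\quad\text{if }\chi^2\ne1.\tag{2}$$
In particular, the $d$ conjugates of $\xi$ are multiplicatively independent, and $\operatorname{Log}\mathcal U\subset\mathbb Q[G]*\ell$.

For a rational $a\times r$ matrix $\mathsf M$, let $\operatorname{den}\mathsf M$ be the order of the image of $\mathsf M\mathbb Z^r$ in $(\mathbb Q/\mathbb Z)^a$. This is the index of $\{s:\mathsf Ms\in\mathbb Z^a\}$ in $\mathbb Z^r$. By duality it is also the index of $\{u:u\mathsf M\in\mathbb Z^r\}$ in $\mathbb Z^a$. For a sum, a product or a block matrix, $\operatorname{den}$ is at most the product of its values on the constituents. Deleting rows does not increase it. For $f\in\mathbb Q[G]$, $\operatorname{den}f$ refers to the matrix of convolution by $f$.

**Lemma 1.** *There are $b,\theta\in\mathbb Q[G]$ and $\varrho\in\mathbb R[G]$ with the following properties. The implied constants are absolute.*

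1. *$b*\ell=\Psi\ell+X\theta+\varrho$ and $\|\varrho\|_1\ll p^2e^{-X}$.*
2. *$\hat b(1)=1$. If $\chi\neq1$, then $|\hat b(\chi)|\gg Xp^{3/2}/\log p$. If $\chi^2\ne1$, then $|\hat b(\chi)|\ll Xp^{3/2}\log p$.*
3. *$\|b\|_1,\|\theta\|_1\le(pX)^{O(1)}$ and $\operatorname{den}b,\ \operatorname{den}\theta\le p^{O(d)}$.*

*Proof.* Let $E/K$ correspond to $P$, and identify $E(\mathbb C)=\mathbb C/(\mathbb Z\tau+\mathbb Z)$. For a nonzero $t=(a_1\tau+a_2)/p\in E[p]$ with $0\le a_i<p$, let $g_t$ be the value at $\tau$ of the corresponding Siegel function. We use these standard facts ([KL, Ch. 2], recalled in [BS, §3.1]):

- The numbers $g_t^{12p}$ are algebraic integers, since $j(P)$ is one. Their product is $\pm p^{12p}$.
- The map $t\mapsto g_t^{12p}$ is $\mathrm{Gal}(\bar K/K)$-equivariant. It is given by a regular function, defined over $\mathbb Q$, on the moduli curve of pairs $(E,t)$.
- With $B_2(z)=z^2-z+\frac16$,
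$$|g_t|=|q|^{B_2(a_1/p)/2}\prod_{n\ge0}\bigl|1-q^{n+a_1/p}\zeta^{a_2}\bigr|\,\bigl|1-q^{n+1-a_1/p}\zeta^{-a_2}\bigr|.$$

The last formula gives
$$\log|g_t|=-\tfrac{pX}2B_2(a_1/p)+[a_1=0]\log|1-\zeta^{a_2}|+O(e^{-X}).\tag{3}$$

The Cartan structure makes $E[p]$ a line over $\mathbb F_{p^2}$. Identify it with $\mathbb F_{p^2}$ by taking the point $1/p$ as a basis. A Galois element acts by $t\mapsto ct$ or by $t\mapsto ct^p$. Its determinant is $\pm\operatorname{Nm}c$, and this is its cyclotomic character. So an element that restricts to $\sigma^u$ on $F$ adds $u$ to $\operatorname{ind}\operatorname{Nm}t$. Hence
$$U_v=\prod_{\operatorname{ind}\operatorname{Nm}t=v}g_t^{12p}$$
lies in $KF$. Since $K\cap F=\mathbb Q$, we may extend $\sigma$ to $KF$ so that it fixes $K$, and then $\sigma U_v=U_{v+1}$. The field $KF$ is abelian over $\mathbb Q$ and its maximal real subfield is $F$. Therefore $V=|U_0|^2$ lies in $\mathcal U$, and $\sigma^vV=|U_v|^2$.

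Define $b$ and $\theta$ by
$$b*\ell=\frac1{24p}\operatorname{Log}V,\qquad \theta(v)=-\frac p2\sum_{\operatorname{ind}\operatorname{Nm}t=v}B_2(a_1/p)\in\frac1{12p}\mathbb Z .$$
If $a_1=0$, then $\operatorname{Nm}t=a_2^2$. So summing (3) gives part 1.

The norm of $V$ is $p^{24p}$, so $\hat b(1)=1$. Now let $\chi\ne1$. The map $\psi(t)=\zeta^{a_1}$ is a nontrivial additive character of $\mathbb F_{p^2}$, and
$$B_2(a_1/p)=\frac1{2\pi^2}\sum_{h\ne0}\frac{\psi(ht)}{h^2}.$$
Also $\sum_t\chi(\operatorname{Nm}t)\psi(ht)=\bar\chi(h)^2\mathcal G$, where $\mathcal G$ is a Gauss sum over $\mathbb F_{p^2}$ of modulus $p$. Thus
$$|\hat\theta(\chi)|=\frac{p^2}{2\pi^2}\Bigl|\sum_{h\ge1}\frac{\bar\chi(h)^2}{h^2}\Bigr|\asymp p^2 .$$
Part 1 gives $\hat b(\chi)\hat\ell(\chi)=X\hat\theta(\chi)+O(p^2)$, which has modulus $\asymp Xp^2$. With (2), this proves part 2 and the bound on $\|b\|_1$. The bounds on $\theta$ follow from its definition.

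It remains to bound $\operatorname{den}b$. Let $\mathcal M=\{u\in\mathbb Q[G]:u*\ell\in\operatorname{Log}\mathcal U\}$. This $\mathbb Z[G]$-module contains $\mathbb Z[G]$ and $24pb$. Hence $\operatorname{den}b\le(24p)^d[\mathcal M:\mathbb Z[G]]$.

Suppose that $\alpha\in\mathcal U$ and $\|\operatorname{Log}\alpha\|_\infty<1/d$. The norm of $\alpha$ is a power of $p$ between $1/e$ and $e$, so $\alpha$ is a unit. Its conjugates lie in $(0,2)$, so $|\operatorname{Nm}_{F/\mathbb Q}(\alpha-1)|<1$, and $\alpha=1$. Thus the points of $\operatorname{Log}\mathcal U$ are $1/d$-separated in the sup norm.

Every class in $\mathcal M/\mathbb Z[G]$ has a representative $u\in[0,1)^G$, and $\|u*\ell\|_\infty\le\|\ell\|_1\le p\log p$. Hence $[\mathcal M:\mathbb Z[G]]\le(2dp\log p+1)^d$. ∎

**Lemma 2.** *There are $\phi_1,\phi_2\in\mathbb Z[G]$ and $\lambda_1,\lambda_2\in\mathbb R$ such that*
$$\|\phi_i\|_\infty\le(pX)^{O_d(1)},\qquad \|\ell-\lambda_1\phi_1-\lambda_2\phi_2\|_2\ll p^2e^{-X}.$$

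*Proof.* Put $\mathcal Tf=(b+\mathbf 1)*f-\Psi f$. By Lemma 1, all eigenvalues of convolution by $b+\mathbf 1$ have modulus at least $3$. So $\mathcal T$ is invertible and $\|\mathcal T^{-1}\|\le1$. Moreover
$$\mathcal T\ell=X\theta+(\log p)\mathbf 1+\varrho.$$
Take for $\phi_1,\phi_2$ the vectors $\mathcal T^{-1}\theta$ and $\mathcal T^{-1}\mathbf 1$ with denominators cleared. Cramer's rule and Lemma 1(3) bound their size. ∎

**Lemma 3.** *$X$ is bounded effectively in terms of $p$ alone.*

*Proof.* Take $d=(p-1)/2\geq 3$. By Siegel's lemma there is a nonzero $s\in\mathbb Z^G$ orthogonal to $\phi_1$ and $\phi_2$, with $\|s\|_\infty\le X^{O_p(1)}$. Then
$$0<\Bigl|\sum_v s(v)\log\sigma^v\xi\Bigr|\le X^{O_p(1)}e^{-X}.$$
Baker's inequality [Bak, Theorem 3.1] says that a nonzero linear form in fixed logarithms of algebraic numbers, with integer coefficients bounded by $B\ge2$, has modulus at least $B^{-O(1)}$. Hence $e^X\le X^{O_p(1)}$. ∎

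## 3. A zero estimate

Let $\mathbb G=\mathbb C^a\times(\mathbb C^\times)^m$, with $a+m\ge1$, and write its group law additively. Let $\gamma:\mathbb Z^r\to\mathbb G$ be a homomorphism and let $S\geq 2$ be an integer. Let $H$ be a subgroup of $\mathbb G$. Call a set $I\subset\{1,\dots,r\}$ *free modulo $H$* if no nonzero $s\in\mathbb Z^r$ supported on $I$, with $\|s\|_\infty\le2S$, has $\gamma(s)\in H$.

**Proposition 4.** *Let $\delta\ge2$ and $\Lambda\ge8$ be integers with $S^\Lambda>\delta^8$. Suppose that for every proper algebraic subgroup $H\subset\mathbb G$ there is a set $I$, free modulo $H$, with $|I|\ge\Lambda\operatorname{codim}H$.*

*Then no nonzero polynomial of total degree at most $\delta$ vanishes on $\gamma(\{0,\dots,R\}^r)$, provided that $R\ge c_0S\log^2(r\delta)$. Here $c_0$ is an absolute constant.*

*Proof.* A *$\delta$-set* is the common zero set in $\mathbb G$ of some polynomials of degree at most $\delta$. The degree of a subvariety is that of its closure in $\mathbb P^{a+m}$. Translations are affine maps, so they preserve degrees and $\delta$-sets.

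If $W$ is irreducible and $Z$ is a $\delta$-set, then
$$\sum_{W'\text{ component of }W\cap Z}\deg W'\cdot\delta^{\dim W'}\le\deg W\cdot\delta^{\dim W}.\tag{4}$$
Indeed, if $W\not\subset Z$, cut $W$ by an equation of $Z$ that does not vanish on it, apply Bézout's inequality, and use induction on $\dim W$. Taking $W=\mathbb G$ shows that a $\delta$-set has at most $\delta^c$ components of codimension $c$.

A *random step* is a vector $z=ue_i\in\mathbb Z^r$, where $i\in\{1,\dots,r\}$ and $u\in\{1,\dots,S\}$ are independent and uniform.

**Step 1: a random step moves components.** Let $\mathcal O$ be a nonempty set of components of a $\delta$-set. Suppose they have codimension at least $c\ge1$ and are translates of one another under $\gamma(\mathbb Z^r)$. We claim that for uniform $W\in\mathcal O$ and a random step $z$,
$$\Pr\bigl[W+\gamma(z)\in\mathcal O\bigr]\le1-\frac c{2r}.\tag{5}$$

The members of $\mathcal O$ have a common stabilizer $H$, and $\operatorname{codim}H\ge\operatorname{codim}W\ge c$. Let $I$ be as in the hypothesis. Then $|I|\ge8$, $|I|\geq c$ and
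$$|\mathcal O|\le\delta^{\operatorname{codim}H}<S^{|I|/8}.\tag{6}$$
It suffices to show that the probability in (5), conditional on $i\in I$, is at most $1/2$.

Suppose not. Form a graph on $\mathcal O$ by joining $W$ to $W+\gamma(ue_i)$ whenever both lie in $\mathcal O$, with $i\in I$ and $1\le u\le S$. Since $I$ is free, this is a simple graph with more than $\frac12|I|S\,|\mathcal O|$ edges. Repeatedly deleting vertices of degree at most $\frac12|I|S$ leaves a nonempty subgraph of minimum degree greater than $\frac12|I|S$.

Each index $i$ accounts for at most $2S$ edges at a vertex. Put $h=\lceil|I|/8\rceil\le|I|/4$. From a fixed vertex of the subgraph there are therefore at least $(|I|S/4)^h$ paths of length $h$ whose edges use distinct indices. By freeness, the endpoint of such a path determines its steps up to order. Hence
$$|\mathcal O|\ge\frac{(|I|S/4)^h}{h!}\ge S^h.$$
This contradicts (6), and proves (5).

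**Step 2: doubling the codimension.** Put $\kappa=8r$ and $\nu=\lceil12\log(\kappa\delta)\rceil$. Let $Z$ be a $\delta$-set whose components all have codimension at least $c\geq 1$. We claim that all components of
$$\bigcap_{s\in\{0,\dots,6\nu S\}^r}\bigl(Z-\gamma(s)\bigr)\tag{7}$$
have codimension at least $2c$.

Give an irreducible variety $W$ the weight $\deg W\cdot(\kappa\delta)^{2c-\operatorname{codim}W}$ if $\operatorname{codim}W<2c$, and weight $0$ otherwise. Let $\Phi(Z)$ be the total weight of the components of $Z$. It is a nonnegative integer, and $\Phi(Z)\le(\kappa\delta)^{2c}$ by (4).

Let $Z'=Z-\gamma(z)$ for a random step $z$. Consider a component of $Z\cap Z'$ that is not a component of $Z$. It is a component of $W\cap Z'$ for some component $W$ of $Z$ of strictly larger dimension. By (4), all such components together have weight at most $\Phi(Z)/\kappa$. By symmetry, the components of $Z\cap Z'$ that are not components of $Z'$ have total weight at most $\Phi(Z')/\kappa=\Phi(Z)/\kappa$.

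The remaining components are those $W$ for which both $W$ and $W+\gamma(z)$ are components of $Z$. Partition the components of $Z$ into classes under translation by $\gamma(\mathbb Z^r)$. The weight is constant on each class, so (5) gives
$$\mathbb E\,\Phi(Z\cap Z')\le\Bigl(1-\frac c{2r}+\frac2\kappa\Bigr)\Phi(Z)\le\Bigl(1-\frac c{4r}\Bigr)\Phi(Z).$$

The set $Z\cap Z'$ is again a $\delta$-set of codimension at least $c$. Iterate the operation $Z\mapsto Z\cap Z'$ with $\nu r$ independent steps. The expected final weight is at most $(\kappa\delta)^{2c}e^{-c\nu/4}<1/2$. So the final weight is $0$ with probability greater than $1/2$. The probability that some index is used at least $6\nu$ times is at most
$$r\binom{\nu r}{6\nu}r^{-6\nu}\le r(e/6)^{6\nu}<\frac12.$$
Hence some sequence of steps gives final weight $0$ and uses each index fewer than $6\nu$ times. The final set is the intersection of the $Z-\gamma(s)$ over all subset sums $s$ of these steps. It therefore contains (7), which proves the claim.

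**Step 3: conclusion.** The hypothesis for $H=0$ gives $\dim\mathbb G\le r$. Start from the zero set $Z$ of a nonzero polynomial of degree at most $\delta$, and apply Step 2 with $c=1,2,4,\dots$. After at most $1+\log_2r$ rounds the set is empty, so it does not contain the identity. Hence $\gamma(s)\notin Z$ for some $s$ with entries between $0$ and $6\nu S(1+\log_2r)$. ∎

## 4. An interpolation determinant

**Proposition 5.** *Let $0<\eta<1/8$, let $n=\lceil16/\eta\rceil$, and let $C\ge1$ be an integer. There is an effective $X_0(\eta,C)$ such that, for $X\ge X_0$, the following situation is impossible.*

*The field $F\subset\mathbb R$ is Galois over $\mathbb Q$, of degree $d\le X^2$. The integers $a,m,k$ satisfy $1\le a,m\le Cd$ and $k\ge d/C$. On a finite set $\mathcal S$ we have integer-valued functions $x_1,\dots,x_a$, and functions $y_1,\dots,y_m$ whose values are totally positive elements of $\mathcal O_F$. They satisfy:*

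**(a)** *$\prod_{i}\max(1,\max_{\mathcal S}|x_i|)\le X^{Cd}$.*

**(b)** *$\sum_i|\log gy_i|\le CdX^{1-2\eta}$ on $\mathcal S$, for every $g\in\mathrm{Gal}(F/\mathbb Q)$.*

**(c)** *For at least $d/C$ elements $g\in\mathrm{Gal}(F/\mathbb Q)$, there are disjoint nonempty sets $\Omega_1,\dots,\Omega_k\subset\{1,\dots,m\}$ and real linear combinations $L_1,\dots,L_k$ of the $x_i$ such that*
$$\Bigl|\sum_{i\in\Omega_l}\log gy_i-L_l\Bigr|\le e^{-X/2}\quad\text{on }\mathcal S\qquad(1\le l\le k).$$

**(d)** *There are $g_1,\dots,g_n\in\mathrm{Gal}(F/\mathbb Q)$ and real linear combinations $x'_1,\dots,x'_{a'}$ of the $x_i$, with $a-2k\le a'\le a$, such that no nonzero polynomial of degree at most $X^4$ in the $a'+nm$ functions $x'_1,\dots,x'_{a'}$ and $g_ty_i$ vanishes on $\mathcal S$.*

*Proof.* The notation $o(\cdot)$ refers to $X\to\infty$, uniformly in all the data once $\eta$ and $C$ are fixed. Put
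$$T=\lceil X^\eta\rceil,\qquad A=\lceil X/\log^2X\rceil,\qquad M=\lceil dX\rceil .$$
For large $X$ we have $aA\le M$ and $2M+nmT\le X^4$. All spans below are real spans of functions on $\mathcal S$.

**Step 1: many independent monomials.** For $0\le t\le n$, let $\mathcal Y_t$ be the set of monomials in the $g_{t'}y_i$, for $t'\le t$ and $i\le m$, with all exponents less than $T$. Let $\rho_t$ be the dimension of the span of the $x^\alpha\mathbf y$ with $|\alpha|\le2M$ and $\mathbf y\in\mathcal Y_t$. By (d),
$$\rho_n\ge\binom{2M+a'}{a'}T^{mn},\qquad\text{while}\qquad \rho_0\le\binom{2M+a}{a}\le\binom{2M+a'}{a'}X^{8k}.$$
So we can fix $t\geq 1$ with
$$\rho_t/\rho_{t-1}\ge T^mX^{-8k/n}\ge T^{m-k/2}.$$

Let $\rho$ be the dimension of the span of the functions
$$x^\alpha\mathbf y\qquad(0\le\alpha_i<A\text{ for all }i,\quad \mathbf y\in\mathcal Y_t).\tag{8}$$
To compare $\rho$ with $\rho_t$, order all pairs $(\alpha,\mathbf y)$ first by $|\alpha|$, then lexicographically by $\alpha$, and then by a fixed order on $\mathcal Y_t$. Call a pair *standard* if its function is not in the span of the functions of earlier pairs. Then $\rho_t$ is the number of standard pairs with $|\alpha|\le2M$.

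The order is compatible with multiplication by each $x_i$. So a standard pair stays standard when $\alpha$ is decreased coordinatewise. Write $\alpha=A\alpha'+\alpha''$ with $0\le\alpha''_i<A$. There are at most $\rho$ standard pairs $(\alpha'',\mathbf y)$, and $|\alpha'|\le2M/A\le4d\log^2X$. Since $a\le Cd$,
$$\rho_t\le\binom{\lfloor2M/A\rfloor+Cd}{Cd}\rho\le\bigl(e(1+4\log^2X)\bigr)^{Cd}\rho=X^{o(d)}\rho .$$
Therefore
$$\rho\ge X^{-o(d)}\,T^{m-k/2}\rho_{t-1}.\tag{9}$$

Choose $\rho$ of the functions (8) as rows, and $\rho$ points of $\mathcal S$ as columns, so that the determinant $\Delta$ of values is nonzero. Then $\Delta\in\mathcal O_F$. By (a) and (b), every conjugate of every entry has modulus at most
$$X^{CdA}\exp(nTCdX^{1-2\eta})=e^{o(dX)}.$$
Also $\rho\le A^aT^{mn}=e^{o(dX)}$. Hence
$$\log|h\Delta|\le\rho\cdot o(dX)\qquad\text{for every }h\in\mathrm{Gal}(F/\mathbb Q).\tag{10}$$

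**Step 2: many conjugates of $\Delta$ are small.** Let $g$ be as in (c), and put $h=gg_t^{-1}$. Each row of the matrix of $h\Delta$ consists of values of a function
$$x^\alpha\cdot h\mathbf y'\cdot(gy)^\beta,\qquad \mathbf y'\in\mathcal Y_{t-1},\quad\beta\in\{0,\dots,T-1\}^m.$$
Choose $i_l\in\Omega_l$ for each $l$, and put $\epsilon_l=\sum_{i\in\Omega_l}\log gy_i-L_l$. Then
$$(gy)^\beta=(gy)^{\beta'}e^ue^{u'},$$
where
$$\beta'=\beta-\sum_l\beta_{i_l}1_{\Omega_l},\qquad u=\sum_l\beta_{i_l}L_l,\qquad u'=\sum_l\beta_{i_l}\epsilon_l .$$
The vector $\beta'$ vanishes at the $k$ indices $i_l$, and its entries lie in $(-T,T)$. So it takes at most $(2T)^{m-k}$ values. By (b) and (c), on $\mathcal S$ we have
$$(gy)^{\beta'}\le e^{o(dX)},\qquad |u|\le T(CdX^{1-2\eta}+k)=o(dX),\qquad |u'|\le e^{-X/3}.$$

Replace $e^u$ by its Taylor polynomial of degree $M-1$. The error is at most $e^{|u|}(e|u|/M)^M\le e^{-M}$. Replace $e^{u'}$ by its Taylor polynomial of degree $k-1$. The error is at most $2e^{-kX/3}$. Since $k\ge d/C$, these replacements change each entry by at most
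$$\exp\Bigl(-\frac{dX}{3C}+o(dX)\Bigr).\tag{11}$$

The modified rows come from the span of the functions
$$\bigl(x^{\alpha}\,h\mathbf y'\bigr)\cdot(gy)^{\beta'}\cdot\epsilon_1^{\mu_1}\cdots\epsilon_k^{\mu_k},\qquad|\alpha|\le2M,\quad\mathbf y'\in\mathcal Y_{t-1},\quad|\mu|<k.$$
The factors $x^\alpha h\mathbf y'$ span a space of dimension $\rho_{t-1}$. This is because $h$ fixes the values of the $x_i$ and preserves the rank of a matrix over $F$. There are at most $4^k$ choices of $\mu$. So the modified matrix has rank at most
$$\rho_{t-1}(2T)^{m-k}4^k\le X^{o(d)}T^{-k/2}\rho\le\rho/2$$
for large $X$. Here we used (9) and $T^{k/2}\ge X^{\eta d/(2C)}$.

Write each row as its modified row plus an error row, and expand the determinant multilinearly. Each nonzero term contains at least $\rho/2$ error rows. By (11),
$$\log|h\Delta|\le\rho\Bigl(-\frac{dX}{6C}+o(dX)\Bigr).\tag{12}$$

**Step 3: the norm.** Inequality (12) holds for at least $d/C$ automorphisms $h$, and (10) holds for the rest. Hence
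$$0\le\log|\operatorname{Nm}_{F/\mathbb Q}\Delta|\le\rho\, d^2X\Bigl(-\frac1{6C^2}+o(1)\Bigr).$$
This is false for large $X$. ∎

## 5. Proof of Theorem A

Fix $0<\eta<1/8$. In this section, implied constants and the words "$X$ large" depend only on $\eta$. Put
$$n=\lceil16/\eta\rceil,\qquad\Lambda=\lceil33/\eta\rceil,\qquad J=2\Lambda.$$
Let $d_0$ be the least power of $2$ with $d_0\ge(J^2+1)2^Jn$. By Lemma 3 we may assume $(p-1)/2\ge d_0^2$. We will derive a contradiction from the assumption
$$X\text{ is large}\qquad\text{and}\qquad\sqrt p\,\log p\le X^{1-4\eta}.\tag{13}$$
This gives $X\ll(\sqrt p\log p)^{1/(1-4\eta)}$. Theorem A then follows from (1) by taking $\eta$ small.

Assume (13). Then $p\le X^2$. Put
$$S=\lceil X^\eta\rceil,\qquad R=\lfloor X^{2\eta}\rfloor,\qquad\delta=\lfloor X^4\rfloor .$$
We have $S^\Lambda>\delta^8$, and $R\ge c_0S\log^2(r\delta)$ for all $r\le Jp$. So the numerical conditions of Proposition 4 hold in both applications below.

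If $d_0$ divides $(p-1)/2$, take $d=d_0$. Otherwise let $d$ be the odd part of $(p-1)/2$, so that $d\ge d_0$. We use the notation of §2 for this $d$.

### 5.1. The multiplicative functions

Let $j=0$, or let $d$ be odd and $j\ge0$. Put $\ell_j=\Psi^j\ell$, so that $\ell_j(u)=\ell(2^{-j}u)$. For $s\in\mathbb Z[G]$ and $v\in G$, define
$$Y_{j,v}(s)=\exp\bigl((s*\ell_j)(v)\bigr)=\prod_{u\in G}\bigl(\sigma^{2^{-j}u}\xi\bigr)^{s(v-u)}.$$
These functions have three properties.

**(Y1)** $\sigma^tY_{j,v}(s)=Y_{j,v+2^jt}(s)$. This follows from the product formula.

**(Y2)** For $s\in\{0,\dots,R\}^G$, the $Y_{j,v}(s)$ are totally positive algebraic integers. By Cauchy–Schwarz, (2) and (13),
$$\sum_{v\in G}|\log Y_{j,v}(s)|\le\sqrt d\,\|s*\ell_j\|_2\ll dR\sqrt p\log p\le dX^{1-2\eta}.$$

**(Y3)** Let $w<d$ and $0\ne(t_0,\dots,t_{w-1})\in\mathbb Z^w$. Then there is $I\subset G$ with $|I|=d-w$ such that $\prod_vY_{j,v}(s)^{t_v}\ne1$ for every nonzero $s$ supported on $I$.

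To prove (Y3), note that the conjugates of $\xi$ are multiplicatively independent. So the product equals $1$ only if $\sum_vt_vs(v-u)=0$ for all $u$. This circulant system has rank at least $d-w$, because $\sum_v t_vz^v$ has fewer than $w$ roots. Let $I$ index $d-w$ independent columns.

In both cases below, (Y1) and (Y2) give condition (b) of Proposition 5.

### 5.2. The case $d=d_0$

Take $\mathcal S=\{0,\dots,R\}^G$, $a=2$ and $m=k=1$. With $\phi_1,\phi_2$ from Lemma 2, put
$$x_i(s)=(s*\phi_i)(0),\qquad y_1=Y_{0,0}.$$
Lemma 2 gives (a), and it gives the inequality in (c) for $g=1$. One automorphism is enough for (c), because we may take $C\ge d_0$.

For (d), take $a'=0$ and $g_t=\sigma^{t-1}$. Apply Proposition 4 to
$$\gamma=(Y_{0,0},\dots,Y_{0,n-1}):\mathbb Z^G\to(\mathbb C^\times)^n.$$
A proper algebraic subgroup lies in the kernel of a nontrivial character. So (Y3) provides a free set of size $d-n\ge\Lambda n$, and (d) holds.

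This contradicts Proposition 5.

### 5.3. The case of odd $d\ge d_0$

Put $k=\lfloor d/d_0\rfloor\ge d/(2d_0)$ and $w=2^Jnk$. Then
$$d-w\ge J^2w.\tag{14}$$

**Iterating the relation.** Applying $\Psi^j$ to Lemma 1(1) gives
$$\ell_{j+1}=(\Psi^jb)*\ell_j-X\Psi^j\theta-\Psi^j\varrho.$$
Let $b_0$ be the identity of the group ring, let $\theta_0=0$, and define
$$b_{j+1}=(\Psi^jb)*b_j,\qquad\theta_{j+1}=(\Psi^jb)*\theta_j-\Psi^j\theta .$$
Since $d$ is odd, $\Psi$ just permutes coordinates. Lemma 1 and induction give, for $0\le j<J$,
$$\|\ell_j-b_j*\ell-X\theta_j\|_1\le X^{O(1)}e^{-X},\tag{15}$$
$$\|b_j\|_1,\ \|\theta_j\|_1\le X^{O(1)},\qquad\operatorname{den}b_j,\ \operatorname{den}\theta_j\le X^{O(d)}.\tag{16}$$

Put $r=Jd$, and write elements of $\mathbb Z^r$ as $s=(s_0,\dots,s_{J-1})$ with blocks $s_j\in\mathbb Z[G]$. Let $\mathcal S=\{0,\dots,R\}^r$, and define
$$f_s=\sum_{j<J}b_j*s_j,\qquad f'_s=\sum_{j<J}\theta_j*s_j .$$
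The functions $y_i$ are the $m=2kJ$ functions $Y_{j,v}(s_j)$ with $0\le j<J$ and $0\le v<2k$.

**The functions $x_i$ and condition (a).** Consider the $a=d+k$ rational linear forms in $s$ given by
$$f_s(v)\quad(v\in G),\qquad f'_s(l)\quad(0\le l<k).\tag{17}$$
By (16), their matrix $\mathsf M$ has entries bounded by $X^{O(1)}$, and $\operatorname{den}\mathsf M\le X^{O(d)}$. By Minkowski's second theorem, the lattice $\{u\in\mathbb Z^a:u\mathsf M\in\mathbb Z^r\}$ contains independent vectors $u_1,\dots,u_a$ with $\prod_i\|u_i\|_\infty\le\operatorname{den}\mathsf M$.

Put $x_i(s)=u_i\mathsf Ms$. These functions are integer-valued and have the same real span as the forms (17). On $\mathcal S$ we have $|x_i|\le\|u_i\|_\infty X^{O(1)}$, so (a) holds.

**Condition (c).** Let $g=\sigma^{-t}$ for an integer $0\le t\le k/2^J$. There are $\gg d$ such automorphisms. For $0\le l<k$, let $\Omega_l$ consist of the indices $(j,\,l+2^jt)$ with $0\le j<J$. These sets are disjoint, and $l+2^jt<2k$. By (Y1) and (15), on $\mathcal S$,
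$$\sum_{j<J}\log gY_{j,\,l+2^jt}(s_j)=\sum_{j<J}(s_j*\ell_j)(l)=(f_s*\ell)(l)+Xf'_s(l)+O\bigl(X^{O(1)}e^{-X}\bigr).$$
The main term is a real linear combination of the forms (17). So (c) holds.

**Condition (d).** Take for the $x'_i$ the $a'=d-1\geq a-2k$ forms $f_s(v)-f_s(0)$ with $v\ne0$. Take $g_t=\sigma^{2k(t-1)}$. By (Y1), the functions $g_ty_i$ are distinct members of the family $Y_{j,v}(s_j)$ with $j<J$ and $0\le v<w$. So it suffices to verify the hypothesis of Proposition 4 for
$$\gamma:\mathbb Z^r\to(\mathbb C[G]/\mathbb C\mathbf 1)\times(\mathbb C^\times)^{Jw},\qquad\gamma(s)=\Bigl(f_s,\ \bigl(Y_{j,v}(s_j)\bigr)_{j<J,\ 0\le v<w}\Bigr).$$
Every algebraic subgroup of the target is a product $H=H_+\times H_\times$ of a vector subspace and an algebraic subgroup of the torus. Let $c=\operatorname{codim}H_+$.

*Claim. There is a set of size $Jc$ that is free modulo $H$.*

We may assume $c\geq 1$. Let $\mathcal N\subset\mathbf 1^\perp$ be the orthogonal complement of the preimage of $H_+$ in $\mathbb C[G]$. It has dimension $c$. Let $\pi$ be the orthogonal projection onto $\mathcal N$, and put $\pi_j(z)=\pi(b_j*z)$.

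Since $d$ is odd, every nontrivial character of $G$ is non-real. By Lemma 1(2), we have $B_-\le|\hat b(\chi)|\le B_+$ for all $\chi\ne1$, where
$$B_-\asymp Xp^{3/2}/\log p,\qquad B_+\asymp Xp^{3/2}\log p .$$
Now $\hat b_j(\chi)=\prod_{i<j}\hat b(\chi^{2^i})$, and $\chi^{2^i}\neq1$ whenever $\chi\ne1$. Hence
$$B_-^j\|z\|_2\le\|\pi_j^*z\|_2\le B_+^j\|z\|_2\qquad(z\in\mathcal N).\tag{18}$$

Write $\pi_j$ as a $c\times d$ matrix, using an orthonormal basis of $\mathcal N$. Choose a set $I_j$ of $c$ columns whose submatrix $\mathsf P_j$ has determinant of largest modulus. By Cramer's rule, $\pi_j=\mathsf P_j\mathsf Z_j$, where all entries of $\mathsf Z_j$ have modulus at most $1$. Thus $\|\mathsf Z_j\|\le d$. By (18), the least singular value of $\mathsf P_j$ is at least $B_-^j/d$.

Let $I$ be the union of the sets $I_j$, each taken in its own block. Suppose $s\ne0$ is supported on $I$ and $\|s\|_\infty\le2S$. Let $j$ be the largest index with $s_j\ne0$. If $j=0$, then $\pi(f_s)=\pi_0(s_0)\ne0$. If $j\geq1$, then
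$$\|\pi(f_s)\|_2\ge\frac{B_-^j}{d}-2JS\sqrt d\,B_+^{j-1}.$$
This is positive for large $X$, because
$$\frac{B_-^j}{B_+^{j-1}}\gg\frac{Xp^{3/2}}{(\log X)^{2J}}\qquad\text{and}\qquad Sd^{3/2}\ll X^\eta p^{3/2}.$$
So $\gamma(s)\notin H$, which proves the claim.

If $H_\times$ is the whole torus, then $\operatorname{codim}H=c$ and the claim suffices. Otherwise a nontrivial character of the torus is trivial on $H_\times$. Apply (Y3) in a block on which this character is nontrivial. This gives a second free set, of size $d-w$. By (14), the larger of the two free sets has size at least
$$\tfrac12(J^2w+Jc)=\Lambda(Jw+c)\ge\Lambda\operatorname{codim}H .$$
So Proposition 4 applies, and (d) holds.

All conditions of Proposition 5 now hold with a constant $C$ depending only on $\eta$. This contradiction proves Theorem A. ∎

## 6. Proofs of Theorem B and Corollary C

We use a special case of the period theorem of Gaudron and Rémond [GR, Théorème 1.3].

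> Let $(\mathsf A,L)$ be a polarized abelian surface over a number field $K'\subset\mathbb C$. Let $\varpi$ be a period of $\mathsf A$ that is not tangent to any proper abelian subvariety. Then
> $$(\deg_L\mathsf A)^{1/2}\le195\cdot2^{13}\,[K':\mathbb Q]\,\|\varpi\|_L^2\,\max\bigl(1,\ h_F(\mathsf A),\ \log([K':\mathbb Q]\|\varpi\|_L^2)\bigr).$$

Here $h_F$ is the stable Faltings height, and $\|\cdot\|_L$ is the norm given by the Riemann form.

The next lemma is of a known type. The construction goes back to Masser and Wüstholz [MW], and explicit bounds of this shape are in [LF] and [Fu]. I include the proof so that every $N$ is covered.

**Lemma 6.** *If $N\geq2$ and $P$ is a non-CM integral point of $X_{ns}^+(N)$ over $K$, then*
$$N\ll2^{\omega(N)}\bigl(\log^+|j(P)|+\log N\bigr),$$
*with an absolute effective constant.*

*Proof.* Let $E/K$ correspond to $P$. Write $E(\mathbb C)=\mathbb C/(\mathbb Z\tau+\mathbb Z)$ with $\tau$ in the fundamental domain. Over an extension $K'/K$ of degree at most $2^{\omega(N)}$, Galois acts on $E[N]\cong\mathcal A_N$ through $\mathcal A_N^\times$.

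The point $1/N$ has exact order $N$, so it is nonzero in each of the fields $\mathcal A_N/p\mathcal A_N$ with $p\mid N$. It therefore generates $E[N]$ over $\mathcal A_N$. Choose $\iota\in\mathcal A_N$ with $\iota(1/N)=\tau/N$. The graph $\Gamma\subset E^2$ of $\iota$ is a subgroup of order $N^2$ defined over $K'$.

Put $\mathsf A=E^2/\Gamma$. Multiplication by $N$ induces an isogeny $\varphi:\mathsf A\to E^2$ of degree $N^2$. Let $L_0$ be the principal polarization of $E$, let $\mu=\lceil|\tau|^2\rceil$, and put $L=\varphi^*(L_0^{\otimes\mu}\boxtimes L_0)$. The vector $\varpi=(1/N,\tau/N)$ is a period of $\mathsf A$, and
$$\deg_L\mathsf A=2\mu N^2,\qquad\|\varpi\|_L^2=\frac{\mu+|\tau|^2}{\operatorname{Im}\tau}\asymp|\tau| .$$
Since $E$ has no CM, the tangent line of any elliptic curve in $E^2$ is spanned by a rational vector. So $\varpi$ is not tangent to a proper abelian subvariety, and the period theorem applies.

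Finally, we have the standard bounds $h_F(\mathsf A)\le2h_F(E)+\log N$ and $h_F(E)\le\frac1{12}h(j(P))+O(1)$. Here $h(j(P))=\log^+|j(P)|$, because $j(P)\in\mathcal O_K$ and $K$ has one infinite place. Also $|\tau|\ll1+\log^+|j(P)|$. Substitute these into the period theorem and divide by $|\tau|$. ∎

**Proof of Theorem B.** Let $P$ be a non-CM integral point of $X_{ns}^+(N)$. Suppose $p\mid N$ and $7\le p\le N^{2/3-\varepsilon}$. Applying Theorem A to the image of $P$ on $X_{ns}^+(p)$ gives
$$\log^+|j(P)|\ll_\varepsilon N^{(2/3-\varepsilon)(3/2+\varepsilon)}\le N^{1-5\varepsilon/6}.$$
Since $2^{\omega(N)}\ll_\varepsilon N^{\varepsilon/3}$, Lemma 6 gives $N\ll_\varepsilon N^{1-\varepsilon/2}$. This bounds $N$ effectively. For $N=p^2$ or $N=pp'$, the least prime factor is at most $N^{1/2}$, so we may take $\varepsilon=1/6$. ∎

**Proof of Corollary C.** Let $N>12$ be a level that is not of the excluded form. Write $N=mN'$, where $m$ has no prime factor above $5$ and $\gcd(N',30)=1$.

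If $N'$ is composite, Theorem B applies with $\varepsilon=1/6$.

Otherwise $N'$ is $1$ or a prime, and $m\notin\{1,2,3,4,5,6,8,10,12\}$. Then $m$ is divisible by one of $9,15,16,20,24,25$. The curves of levels $9,16,25$ have at least three cusps, and those of levels $15,20,24$ have positive genus [Ba2]. By Siegel's theorem, these six curves have finitely many integral points over $\mathbb Q$. So $|j(P)|$ is bounded independently of $N$. If $P$ is not CM, Lemma 6 then bounds $N$. ∎
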